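\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\by}{\mathbf y}
\newcommand{\bff}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[An exponential filling constant]{Gromov's filling inequality holds with an exponential constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

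\begin{abstract}
Gromov proved that every Lipschitz $n$-cycle $z$ in an $L^\infty$-space, with coefficients in $\Z$ or $\Z_2$, has filling volume at most $C_n\Vol(z)^{1+1/n}$. Wenger obtained $C_n\le 27^n\,n!$ for the mass$*$ volume. We remove the factorial: $C_n\le C^n$ for an absolute constant $C$, both for mass$*$ and for the inscribed Riemannian volume. The main step is an approximate factorization of finite subsets of $\ell_\infty^N$ through open subsets of Euclidean space. It is proved by an entropy argument over many scales.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=L^\infty(\Omega)$ be the space of bounded functions on a set $\Omega$, with the supremum norm. A \emph{$k$-chain} is a singular Lipschitz chain $c=\sum m_i\varphi_i$ with coefficients in $\Z$ or $\Z_2$. The coefficient group is fixed throughout.

We use two standard notions of volume \cite{Gr,Iv}. For a seminorm $s$ on $\R^k$ put
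\begin{align*}
J(s)&=\inf\{\sqrt{\det Q}:\ Q\text{ a positive definite quadratic form},\ s^2\le Q\},\\
J^*(s)&=\max\{|\det(\xi_1,\dots,\xi_k)|:\ \xi_i\text{ linear forms},\ |\xi_i|\le s\}.
\end{align*}
The \emph{inscribed Riemannian volume} of $c$ is $\Vol(c)=\sum|m_i|\int J(\operatorname{md}\varphi_i)$, where $\operatorname{md}$ is the metric differential \cite{Ki}. Gromov's \emph{mass$*$ volume} $\Vol^*$ is defined in the same way from $J^*$. For a cycle $z$, let $\Fill(z)$ and $\Fill^*(z)$ be the infima of $\Vol(c)$ and $\Vol^*(c)$ over chains $c$ with $\partial c=z$. Let $C_n$ and $C_n^*$ be the least constants such that
\[
\Fill(z)\le C_n\Vol(z)^{1+\frac1n},\qquad \Fill^*(z)\le C_n^*\Vol^*(z)^{1+\frac1n}
\]
for all $n$-cycles in all $L^\infty$-spaces.

\subsection*{Previous results}
Gromov \cite{Gr} proved that these constants are finite. Wenger \cite{We} gave a short proof with the smaller bound
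\[
C_n^*\le 27^n\,n!.
\]
To my knowledge this is the best bound stated in the literature for general $n$. It comes from the recursion $C_n^*\le 27n\,(C_{n-1}^*)^{(n-1)/n}$. Solving the recursion exactly gives $n^{n/2}e^{O(n)}$, which is still superexponential.

Much more is known about two neighbouring problems. Nabutovsky \cite{Na} proved the filling \emph{radius} and systolic inequalities with constants linear in $n$. His argument bypasses the filling inequality and does not estimate the volume of a filling. The sharp filling constant for integral cycles is known in Euclidean space \cite{Al} and, since 2026, in all $\mathrm{CAT}(0)$ spaces \cite{OAI,Ly}. Those proofs use Euclidean comparison geometry, which is not available in $L^\infty$.

\subsection*{New results}

\begin{mainthm}\label{thm:A}
For every $n\ge1$, and for coefficients in $\Z$ or $\Z_2$,
\[
C_n\le 2^{48n}\qquad\text{and}\qquad C_n^*\le 2^{50n}.
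\]
\end{mainthm}

The base of the exponential has not been optimized. On the way we also show that both constants are at most $9^{n+1}n^{(n+1)/4}$, which is smaller than $27^n n!$ for every $n\ge2$.

The same bounds hold in every injective metric space, because such a space is a $1$-Lipschitz retract of an $L^\infty$-space. Applying Theorem~\ref{thm:A} to the Kuratowski embedding of a closed Riemannian $n$-manifold $M$ gives
\[
\operatorname{FillVol}(M)\le 2^{48n}\Vol(M)^{1+1/n}.
\]
Here the filling may be measured with any Finsler volume (Hausdorff, Holmes--Thompson, mass$*$), since the inscribed Riemannian volume is the largest one.

The main new ingredient concerns finite metric spaces. Let $V$ be a finite-dimensional normed space and $\Phi=(\Phi_a):V\to\ell_2^{N'}$ a Lipschitz map. Define its \emph{energy} $\En(\Phi)$ as the least $B$ such that
\[
\sum_a|\nabla(\Phi_a\circ\iota)|^2\le B\quad\text{almost everywhere}
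\]
for every $k$ and every affine $1$-Lipschitz map $\iota:\ell_2^k\to V$. For linear maps this is the square of the $2$-summing norm. Clearly $\En(\Phi\oplus\Phi')\le\En(\Phi)+\En(\Phi')$ and $\En(t\Phi)=t^2\En(\Phi)$. The case $k=1$ shows that $\Phi$ is $\sqrt{\En(\Phi)}$-Lipschitz.

\begin{mainthm}\label{thm:B}
Let $L\ge2$ be an integer, let $Y\subset\ell_\infty^N$ satisfy $1\le|Y|\le e^{L^2}$, and let $r>0$. There are a Lipschitz map $\Phi:\ell_\infty^N\to\ell_2^{N'}$, for some $N'$, and a locally $1$-Lipschitz map $\Psi$ from the open $r$-neighbourhood of $\Phi(Y)$ to $\ell_\infty^N$, such that
\[
\En(\Phi)\le 5\cdot10^9L,\qquad \|\Psi(\Phi(y))-y\|\le 2^{13}L^2\,16^L\,r\quad(y\in Y).
\]
\end{mainthm}

Theorem~\ref{thm:B} removes the factorial as follows. We use the inequality in dimension $n-1$ only to move a cycle of unit volume close to a set of $e^{O(n^2)}$ points. So we can take $L=O(n)$. By the arithmetic--geometric mean inequality, a map of energy $O(n)$ multiplies $n$-volumes by at most $e^{O(n)}$. We fill the image of the cycle in Euclidean space and return by $\Psi$. The displacement of $\Psi\circ\Phi$ is also $e^{O(n)}$.

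I do not know whether exponential growth of $C_n$ is necessary. The construction of $\Psi$ uses the maximum norm, so the proof does not cover arbitrary Banach spaces. Nor does it give an exponential constant when arbitrary cycles are measured by Hausdorff or Holmes--Thompson volume.

\subsection*{Sources of ideas}
Section~\ref{sec:thin} is a variational form of Gromov's procedure of cutting off thin fingers; compare \cite{Gr,AK,We}. Bounding a Jacobian by a trace with respect to the John ellipsoid follows Burago and Ivanov \cite{BI}. Lemma~\ref{lem:test} combines Assouad's colouring argument \cite{As} with a choice of scales as in \cite{KLMN}. The adaptive questions in Proposition~\ref{prop:predict} are inspired by private multiplicative weights \cite{HR} and stochastic localization \cite{El}. Their analysis uses the mutual information method of \cite{RZ} in the chained form of \cite{AAV}. The map $\psi$ in Section~\ref{sec:proofB} is the exponential mechanism of \cite{MT}.

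Logarithms are natural.

\section{Volumes and chains}\label{sec:prelim}

\subsection{Comparison of the two volumes}
We have
\begin{equation}\label{eq:compare}
J^*\le J\le e^{k/2}J^*\ \text{ on }\R^k,\qquad\text{and hence}\qquad C_n^*\le e^{(n+1)/2}C_n .
\end{equation}
The first inequality is Hadamard's. For the second we may assume that $s$ is a norm whose John ellipsoid is the Euclidean unit ball, so that $J(s)=1$. By John's theorem \cite{Jo} there are linear forms $\xi_i$ with $|\xi_i|\le s$ and weights $c_i>0$ with $\sum c_i\,\xi_i\otimes\xi_i=\mathrm{Id}$ and $\sum c_i=k$. The Cauchy--Binet formula gives
\[
1=\sum_{|I|=k}\Big(\prod_{i\in I}c_i\Big)\det(\xi_i)_{i\in I}^2\le\frac{k^k}{k!}J^*(s)^2\le e^kJ^*(s)^2 .
\]
From now on we use only $\Vol$. Locally $1$-Lipschitz maps do not increase it.

\subsection{Homotopies and cones}
Let $s$ be a seminorm on $\R\times\R^k$ and $Q$ a positive semidefinite form on $\R^k$. Since $(a+b)^2\le(k+1)a^2+(1+\frac1k)b^2$,
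\begin{equation}\label{eq:homotopy}
s(\tau,v)\le R|\tau|+\sqrt{Q(v)}\quad\Longrightarrow\quad J(s)\le\sqrt{e(k+1)}\,R\sqrt{\det Q}.
\end{equation}

This reduces our problem to finite dimensions. Let $z$ be an $n$-cycle in $L^\infty(\Omega)$ and take a finite $\eps$-net of its support. Partition $\Omega$ into finitely many nonempty sets on which each function in the net oscillates by at most $\eps$. Evaluation at one point of each set defines a norm-one projection $P$ onto a space of step functions isometric to $\ell_\infty^N$. On $\spt z$ we have $\|Px-x\|\le3\eps$. By \eqref{eq:homotopy}, the linear homotopy from $z$ to $P_\#z$ has volume at most $3\eps\sqrt{e(n+1)}\Vol(z)$. So \emph{it suffices to prove our bounds in the spaces $\ell_\infty^N$.}

In the rest of this section and in the next, $V$ is either $\ell_\infty^N$ or $\ell_2^N$. Fix a polyhedral norm $p$ on $V$ with $p\le\|\cdot\|\le2p$, taking $p=\|\cdot\|$ if $V=\ell_\infty^N$. Write $D(x,t)$ for closed $p$-balls. Each of them is a $1$-Lipschitz retract of $V$, by truncation of coordinates or by nearest point projection. Put
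\[
\kappa_k=\sqrt{e/k}\ \text{ if }V=\ell_\infty^N,\qquad \kappa_k=2/k\ \text{ if }V=\ell_2^N .
\]
For $k\ge1$, every $k$-cycle $u$ in $D(x,t)$ satisfies
\begin{equation}\label{eq:cone}
\Fill(u)\le\kappa_k\,t\Vol(u).
\end{equation}
Indeed, in $\ell_2^N$ the cone over $u$ from $x$ has volume at most $\frac{2t}{k+1}\Vol(u)$. In $\ell_\infty^N$ it has volume at most $\sqrt{e(k+1)}\,t\Vol(u)\int_0^1a^k\,da$, by \eqref{eq:homotopy}.

\subsection{Polyhedral chains}
A \emph{polyhedral chain} is a simplicial chain of a finite geometric simplicial complex in $V$. We regard it as a singular chain by ordering the vertices. Subdivision preserves volume and support, and it changes a cycle by the boundary of a chain of volume zero lying in its support. We therefore subdivide freely and suppress these corrections. In particular, the restriction $c|D$ of a polyhedral chain to a polyhedron $D$ is a polyhedral chain. We use three standard facts, for $k\ge1$.

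\smallskip\noindent\textbf{(P1) Approximation.}
\emph{Let $c$ be a $k$-chain whose boundary is polyhedral or zero, and let $\eps>0$. There is a polyhedral chain $c'$ with $\partial c'=\partial c$ and $\Vol(c')\le\Vol(c)+\eps$, lying in both the convex hull and the $\eps$-neighbourhood of $\spt c$. If $c$ is a cycle, then $c-c'$ bounds a chain of volume at most $\eps$ in that neighbourhood.}

To see this, replace each singular simplex by its piecewise affine interpolant on the edgewise subdivision of order $m$. This operation commutes with $\partial$ and fixes affine simplices. As $m\to\infty$, the interpolants have bounded Lipschitz constants and converge uniformly, and their differentials converge almost everywhere. So their volumes converge, and the linear homotopies have volume $O(1/m)$. The interpolated chain lies in a polyhedron $K$ of dimension at most $k$. Triangulate $K$ compatibly with all the affine pieces, and let $c'$ be the class of the chain in $H_k(K,K^{(k-1)})$. Passing to $c'$ does not increase volume. It changes a cycle by the boundary of a Lipschitz chain in $K$, whose $(k+1)$-volume is zero.

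\smallskip\noindent\textbf{(P2) Slicing.}
\emph{Let $c$ be a polyhedral $k$-chain and $h$ a piecewise affine $1$-Lipschitz function. Put $c_t=c|\{h\le t\}$. Then $\Vol(\partial(c_t)-(\partial c)_t)\le\frac{d}{dt}\Vol(c_t)$ for almost every $t$.}

This is the Euclidean coarea formula on each simplex, equipped with the metric of its John ellipsoid.

\smallskip\noindent\textbf{(P3) Small cycles} (Federer--Fleming \cite{FF}; see \cite[\S3.1]{Gr}).
\emph{Given $V$, $k$ and $\eps>0$, every polyhedral $k$-cycle of sufficiently small volume bounds a polyhedral chain of volume at most $\eps$ in the $\eps$-neighbourhood of its support.}

The threshold in (P3) depends on $V$. It will not enter our constants.

\section{Cutting off thin parts}\label{sec:thin}

Call $\gamma>0$ a \emph{$k$-constant} for $V$ if $\Fill(u)\le\gamma\Vol(u)^{1+1/k}$ for all $k$-cycles $u$ in $V$. By scaling, it is equivalent that $\Fill(u)\le\gamma$ whenever $\Vol(u)<1$.

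\begin{lemma}\label{lem:prune}
Let $k\ge2$, let $\gamma$ be a $(k-1)$-constant for $V$, let $K\subset V$ be compact, and let $\rho,\eps>0$. Put $\theta=(\rho/k)^k(3\gamma)^{1-k}$. There is $\delta\in(0,\eps)$ with the following property. Suppose that $c$ is a polyhedral $k$-chain in $K$ and that
\begin{equation}\label{eq:quasimin}
\Vol(c|D)\le2\Fill(\partial(c|D))+\delta
\end{equation}
for all balls $D=D(x,t)$ with $t\le2\rho$ that miss $\spt\partial c$. Then there are a set $Y\subset K$ with $|Y|\le\Vol(c)/\theta$ and a polyhedral chain $c'$ such that $\partial c'=\partial c$, $\Vol(c-c')\le\eps$, and $\spt c'$ lies within $p$-distance $6\rho$ of $Y\cup\spt\partial c$. If the last set is empty, then $c'=0$.
\end{lemma}

\begin{proof}
Consider a point $x\in K$ at $p$-distance more than $2\rho$ from $\spt\partial c$, and put $v(t)=\Vol(c|D(x,t))$. Call $x$ \emph{thin} if $v(\rho)\le3\delta$, and \emph{thick} otherwise. If $x$ is thick, then \eqref{eq:quasimin} and (P2) give $v\le3\gamma(v')^{k/(k-1)}$ almost everywhere on $(\rho,2\rho)$. Hence $(v^{1/k})'\ge\frac1k(3\gamma)^{-(k-1)/k}$ there. Since $v$ is nondecreasing, $v(2\rho)\ge\theta$.

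Let $Y$ be a maximal set of thick points for which the balls $D(y,2\rho)$ are disjoint. Then $|Y|\le\Vol(c)/\theta$. Let $h$ be the $p$-distance from $Y\cup\spt\partial c$. All points of $K\cap\{h>4\rho\}$ are thin. A maximal $\rho$-separated set of such points has at most $n_0$ elements, where $n_0$ depends only on $K$, $p$ and $\rho$. So the part of $c$ in $\{h>4\rho\}$ has volume at most $3n_0\delta$.

If $Y\cup\spt\partial c$ is empty, take $c'=0$. Otherwise $h$ is piecewise affine, and by (P2) there is $t\in(4\rho,5\rho)$ for which the cycle $\partial(c_t)-\partial c$ has volume at most $3n_0\delta/\rho$. If $\delta$ is small, (P3) fills this cycle by a polyhedral chain $b$ in $\{h\le6\rho\}$ with $\Vol(b)\le\eps/2$. Take $c'=c_t-b$. In both cases $\Vol(c-c')\le\eps$ once $3n_0\delta\le\eps/2$.
\end{proof}

\begin{lemma}\label{lem:thick}
Let $n\ge2$, let $\gamma$ be an $(n-1)$-constant for $V$, and let $\rho>0$. For every $n$-cycle $z$ with $\Vol(z)<1$ there are a finite set $Y$ and a polyhedral cycle $z'$, lying within $p$-distance $6\rho$ of $Y$, such that
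\[
|Y|<(n/\rho)^n(3\gamma)^{n-1},\qquad\Vol(z')<1,\qquad\Fill(z-z')<6\kappa_n\rho .
\]
\end{lemma}

\begin{proof}
On $n$-cycles consider the functional
\[
G(u)=\Vol(u)+\frac{\Fill(z-u)}{6\kappa_n\rho}.
\]
Its infimum is at most $G(z)<1$. Let $K$ be a $p$-ball containing $\spt z$. Fix a small $\eps>0$ and take $\delta$ from Lemma~\ref{lem:prune}. Retraction onto $K$ does not increase $G$. So by (P1) there is a polyhedral cycle $c$ in $K$ with $G(c)\le\inf G+2\delta/3$.

Let $D$ be a $p$-ball of radius at most $2\rho$, and let $b$ be any filling of $\partial(c|D)$. After retracting, we may assume that $b$ lies in $D$. Compare $c$ with $c-c|D+b$, and apply \eqref{eq:cone} to the cycle $c|D-b$. This gives
\[
0\le-\Vol(c|D)+\Vol(b)+\tfrac13\big(\Vol(c|D)+\Vol(b)\big)+\tfrac23\delta .
\]
Thus \eqref{eq:quasimin} holds. Let $Y$ and $z'=c'$ be given by Lemma~\ref{lem:prune}. The cycle $c-z'$ has volume at most $\eps$ and lies in a ball that does not depend on $\eps$. By \eqref{eq:cone}, both $G(c)$ and $G(z')$ are less than $1$ if $\eps$ is small. The three inequalities follow.
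\end{proof}

\begin{cor}\label{cor:elementary}
For every $n\ge1$, the number $(18\sqrt{en})^{(n+1)/2}$ is an $n$-constant for $\ell_\infty^N$, and $6^{n+1}$ is an $n$-constant for $\ell_2^N$.
\end{cor}

\begin{proof}
Put $\lambda_n=18n\kappa_n$, which is nondecreasing in $n$. We show that $\lambda_n^{(n+1)/2}$ is an $n$-constant. A connected polyhedral $1$-cycle has diameter at most its volume, so the case $n=1$ follows from \eqref{eq:cone} and (P1). For $n\ge2$ apply Lemma~\ref{lem:thick} with $\gamma=\lambda_{n-1}^{n/2}$ and $\rho=n(3\gamma)^{(n-1)/n}$. Then $Y$ is empty, so $z'=0$ and $\Fill(z)\le\lambda_n\gamma^{(n-1)/n}\le\lambda_n^{(n+1)/2}$.
\end{proof}

Since $18e^{3/2}<81$, this and \eqref{eq:compare} give $C_n,C_n^*\le9^{n+1}n^{(n+1)/4}$, as stated in the introduction. We also need Euclidean fillings with controlled support. Crude constants suffice.

\begin{cor}\label{cor:euclid}
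Every $n$-cycle $w$ in $\ell_2^N$ with $\Vol(w)<\beta^n$ bounds a chain of volume less than $(6\beta)^{n+1}$ lying within distance $n6^{n+4}\beta$ of $\spt w$.
\end{cor}

\begin{proof}
By scaling, let $\beta=1$. By (P1) it suffices to treat polyhedral $w$, with the smaller distance $(n+1)6^{n+3}$. We have $\Fill(w)<6^{n+1}$. Use Lemma~\ref{lem:prune} with $k=n+1$, $\gamma=6^{n+1}$, $\rho=3(n+1)\gamma$, a $p$-ball $K\supset\spt w$, and a small $\eps$. Then $\theta=3\gamma$.

By retraction and (P1), there is a polyhedral filling $c$ of $w$ in $K$ with $\Vol(c)\le\Fill(w)+\delta$. It satisfies \eqref{eq:quasimin}, because $c|D$ may be replaced by any chain with the same boundary. Since $\Vol(c)<\theta$, the set $Y$ is empty. So $c'$ lies within Euclidean distance $12\rho=(n+1)6^{n+3}$ of $\spt w$, and $\Vol(c')\le\Fill(w)+2\eps<6^{n+1}$.
\end{proof}

\section{Factorization through Euclidean space}

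In this section $V=\ell_\infty^N$, and $L$, $Y$, $r$ are as in Theorem~\ref{thm:B}. Define scales
\[
\sigma_j=2^{L-j}\cdot32L^2r\quad(1\le j\le L),\qquad s=484\,\sigma_1=7744\,L^2\,2^L r .
\]
A \emph{walk} is a sequence $\omega=(y_0,\dots,y_k)$ in $Y$ with $\|y_{l+1}-y_l\|\le\sigma_L$ for all $l$. For a map $\phi$ into Euclidean space put $\len_\phi(\omega)=\sum_l|\phi(y_{l+1})-\phi(y_l)|$.

We will construct a map of energy $O(L)$ under which every walk with distant endpoints remains long. Its building blocks are maps $\phi:V\to\R^A$, with $A$ finite, such that $\phi_a\ge0$ and $\sum_a\phi_a^2=1$. We regard $P_x(a)=\phi_a(x)^2$ as a probability distribution on $A$. For every $S\subset A$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:hellinger}
P_x(S)-P_{x'}(S)\le\tfrac12\sum_a|\phi_a(x)^2-\phi_a(x')^2|\le|\phi(x)-\phi(x')| .
\end{equation}

\subsection{A small family of test functions}

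\begin{lemma}\label{lem:test}
There is a nonempty family $\F$ of at most $Le^L$ bounded $1$-Lipschitz functions on $V$ with the following property. Every walk can be cut into consecutive subwalks so that:
\begin{enumerate}
\item the endpoints of the last subwalk are at distance at most $8^Ls$;
\item for each other subwalk, from $y$ to $y'$ say, some $f\in\F$ satisfies
\[
f(y')-f(y)\ge\max\{s,\ \tfrac16\|y'-y\|\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s_i=8^is$, and let $\mu(y,t)$ be the number of points of $Y$ in the closed ball $B(y,t)$. For $0\le i<L$, call $y\in Y$ \emph{$i$-regular} if $\mu(y,8s_i)\le e^L\mu(y,s_i)$. Since $|Y|\le e^{L^2}$, every $y\in Y$ is $i$-regular for some $i$.

Let $Z_i$ be a maximal set of $i$-regular points with mutual distances greater than $2s_i$. Order it so that $\mu(\cdot,s_i)$ is nonincreasing. Fix $w\in Z_i$, and consider $w$ together with its predecessors at distance at most $7s_i$ from $w$. The $s_i$-balls around these points are disjoint, lie in $B(w,8s_i)$, and each contain at least $\mu(w,s_i)$ points of $Y$. So there are at most $e^L$ such points. Greedy colouring therefore divides $Z_i$ into at most $e^L$ classes, in each of which the mutual distances exceed $7s_i$. For every $i$ and every nonempty class $Z\subset Z_i$, put into $\F$ the function
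\[
f=\min\{3s_i,\dist(\cdot,Z)\}.
\]

Given a walk $(y_0,\dots,y_k)$, choose $i$ and $w\in Z_i$ with $\|y_0-w\|\le2s_i$. If all terms are at distance less than $3s_i$ from $w$, then $\|y_k-y_0\|\le5s_i\le8^Ls$, and we stop. Otherwise let $y_l$ be the first term with $\|y_l-w\|\ge3s_i$. Then $l\ge1$, and $\|y_l-w\|\le4s_i$ because $\sigma_L\le s_i$. The function $f$ belonging to the class of $w$ satisfies $f(y_l)=3s_i$ and $f(y_0)\le2s_i$. Also $\|y_l-y_0\|\le6s_i$. So $(y_0,\dots,y_l)$ satisfies (2). Repeat with $(y_l,\dots,y_k)$.
\end{proof}

\subsection{Predicting the test functions}
We now have $\log|Y|\le L^2$ and $\log|\F|=O(L)$. Spread over $L$ scales, this is $O(L)$ units of information per scale about a point, and $O(1)$ units per scale about a test function. In the next proposition the first bound controls the energy and the second controls the error.

\begin{prop}\label{prop:predict}
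For $1\le j\le L$ there are a finite set $A_j$, a Lipschitz map $\phi^j:V\to\R^{A_j}$, and real numbers $m^j_a(f)$ for $a\in A_j$ and $f\in\F$, with the following properties. First,
\begin{equation}\label{eq:admissible}
\phi^j_a\ge0,\qquad\sum_a(\phi^j_a)^2=1,\qquad\En(\sigma_j\phi^j)\le56L .
\end{equation}
Second, the error probabilities
\[
\err_j(y,f)=\sum_{a:\ |f(y)-m^j_a(f)|>60\sigma_j}\phi^j_a(y)^2
\]
satisfy
\begin{equation}\label{eq:error}
\frac1L\sum_{j=1}^L\err_j(y,f)<\frac14\qquad\text{for all }y\in Y,\ f\in\F .
\end{equation}
\end{prop}

We use basic facts about Shannon entropy $H$, mutual information $I$ and relative entropy $\KL$ on countable sets \cite{CT}. These include Pinsker's inequality $|P(S)-P'(S)|\le\sqrt{\KL(P\|P')/2}$ and the following consequence of Jensen's inequality, valid for bounded $u$:
\begin{equation}\label{eq:DV}
\int u\,dP\le\KL(P\|P')+\log\int e^u\,dP' .
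\end{equation}

\begin{proof}
\emph{Step 1: reduction to an average.}
Each choice of data satisfying \eqref{eq:admissible} gives a vector $\frac1L\sum_j\err_j\in\R^{Y\times\F}$. These vectors form a convex set. Indeed, two choices can be combined as $\sqrt t\,\phi^j\oplus\sqrt{1-t}\,\tilde\phi^j$ on the disjoint union of their index sets. Suppose that this convex set misses the open set of vectors with all coordinates less than $1/4$. By separation, there is then a probability measure $\nu$ on $Y\times\F$ against which each of its vectors has integral at least $1/4$.

So it suffices to fix an arbitrary probability measure $\nu$ and to obtain \eqref{eq:error} on average with respect to $\nu$. Let $(\by,\bff)$ be a random pair with law $\nu$. Its two components need not be independent.

\smallskip
\emph{Step 2: a sequence of questions.}
Choose $\eta>0$ so small that all the functions
\[
q=\eta\exp(\pm g/\sigma_j),\qquad g\in\F,\ 1\le j\le L,
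\]
are at most $1/2$ on $V$. They have a common lower bound $q_0>0$. Call such a function a \emph{question of level $j$}. When it is asked at a point $x\in V$, the answer is ``yes'' with probability $q(x)$ and ``no'' otherwise. Each answer uses fresh independent randomness.

For a probability measure $\pi$ on $Y$ put $\pi^q=q\pi/\int q\,d\pi$. Call $\pi$ \emph{$j$-settled} if $\KL(\pi^q\|\pi)\le1/8$ for all questions $q$ of level $j$.

We ask questions at $\by$ in stages $j=1,\dots,L$. Let $a$ be the string of answers received so far, and let $\pi_a$ be the conditional law of $\by$ given these answers. In stage $j$, if $\pi_a$ is $j$-settled, the stage ends. Otherwise we ask the first question $q$ of level $j$, in some fixed order, for which $\KL(\pi_a^q\|\pi_a)>1/8$, and repeat. The current stage and the next question are deterministic functions of $a$.

If the current law is $\pi$ and we ask $q$, the expected decrease of its entropy is
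\[
\Pr(\text{yes})\KL(\pi^q\|\pi)+\Pr(\text{no})\KL(\pi^{1-q}\|\pi)\ge\tfrac18\Pr(\text{yes}).
\]
The initial entropy is at most $\log|Y|\le L^2$, and entropy is nonnegative. Let $n_j$ be the number of yes answers in stage $j$. Summing over the first $m$ questions and letting $m\to\infty$, we get
\begin{equation}\label{eq:yes}
\sum_{j=1}^L\E\,n_j\le8L^2 .
\end{equation}
Since $\Pr(\text{yes})\ge q_0$ for every question, the expected number of questions is finite. So all stages end almost surely. Let $T_j$ be the full string of answers at the end of stage $j$. The conditional law of $\by$ given $T_j$ is $\pi_{T_j}$, and it is $j$-settled.

\smallskip
\emph{Step 3: settled measures are concentrated.}
Let $\pi$ be $j$-settled, let $g\in\F$, and put $\bar g=\int g\,d\pi$. We claim that
\begin{equation}\label{eq:conc}
\int\exp(|g-\bar g|/\sigma_j)\,d\pi\le5 .
\end{equation}
Let $m$ be a median of $g$. Fix a sign, and put $q=\eta e^{\pm g/\sigma_j}$ and $S=\{\pm(g-m)\le0\}$. Then $\pi(S)\ge1/2$. By Pinsker's inequality,
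\[
\frac{\pi(S)}2\le\pi(S)-\frac14\le\pi^q(S)\le\frac{\pi(S)}{\int e^{\pm(g-m)/\sigma_j}\,d\pi}.
\]
So $\int e^{\pm(g-m)/\sigma_j}\,d\pi\le2$ for both signs. By Jensen's inequality, $t=(\bar g-m)/\sigma_j$ satisfies $|t|\le\log2$. The integral in \eqref{eq:conc} is therefore at most $2e^t+2e^{-t}\le5$.

\smallskip
\emph{Step 4: predicting $\bff(\by)$.}
We cannot apply \eqref{eq:conc} directly to $\bff$, because $\bff$ may depend on $\by$. Put $T_{L+1}=(T_L,\by)$. For each fixed $g\in\F$ define
\[
M_j(g)=\E[g(\by)\mid T_j],\qquad1\le j\le L+1 .
\]
This is a martingale, since $T_{j+1}$ determines $T_j$, and $M_{L+1}(g)=g(\by)$. By \eqref{eq:conc} and Jensen's inequality,
\begin{equation}\label{eq:increment}
\E\big[\exp(|M_{j+1}(g)-M_j(g)|/\sigma_j)\mid T_j\big]\le5\qquad(g\in\F,\ j\le L).
\end{equation}
Write $M_j(\bff)$ for the result of substituting $g=\bff$, and put
\[
I_j=I(\bff;T_{j+1}\mid T_j)=H(\bff\mid T_j)-H(\bff\mid T_{j+1}).
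\]
Then $\sum_jI_j\le\log|\F|\le L+\log L$.

Condition on $T_j$ and apply \eqref{eq:DV} to $u=|M_{j+1}(\bff)-M_j(\bff)|/\sigma_j$. Take for $P$ the conditional joint law of $(\bff,T_{j+1})$, and for $P'$ the product of its two marginals. By \eqref{eq:increment}, $\int e^u\,dP'\le5$. Averaging over $T_j$ gives
\[
\E|M_{j+1}(\bff)-M_j(\bff)|\le\sigma_j(\log5+I_j).
\]
Summing the increments, we obtain
\begin{align*}
\frac1L\sum_{j=1}^L\frac{\E|\bff(\by)-M_j(\bff)|}{\sigma_j}
&\le\frac1L\sum_{j=1}^L\sum_{i=j}^L2^{j-i}(\log5+I_i)\\
&\le2\Big(\log5+1+\frac{\log L}L\Big)<6 .
\end{align*}
By Markov's inequality,
\begin{equation}\label{eq:markov1}
\frac1L\sum_j\Pr\big(|\bff(\by)-M_j(\bff)|>60\sigma_j\big)<\frac1{10}.
\end{equation}

\smallskip
\emph{Step 5: truncation.}
For fixed $j$, give a yes answer in stage $i\le j$ the weight $\sigma_j^2/\sigma_i^2=4^{i-j}\le1$. Let $W_j=\sum_{i\le j}4^{i-j}n_i$ be the total weight. By \eqref{eq:yes}, $\sum_j\E W_j\le\frac43\cdot8L^2<11L^2$. Hence
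\begin{equation}\label{eq:markov2}
\frac1L\sum_j\Pr(W_j\ge110L)<\frac1{10}.
\end{equation}
Choose $m_0$ such that, with probability at least $19/20$, fewer than $m_0$ questions are asked in all.

The \emph{$j$-th truncated procedure} follows the rules of Step 2 until the end of stage $j$, but stops as soon as the accumulated weight is at least $110L$ or $m_0$ questions have been asked. It is a finite binary decision tree, and the weight along each branch is at most $110L+1$. Let $A_j$ be its set of leaves, viewed as answer strings.

The questions of this fixed tree can be asked at any $x\in V$. Let $\phi^j_a(x)$ be the square root of the probability of reaching the leaf $a$. It is a finite product of functions $\sqrt q$ and $\sqrt{1-q}$, so it is Lipschitz. Put $m^j_a(g)=\int g\,d\pi_a$. When the questions are asked at $\by$ and no early stop occurs, the leaf is $T_j$ and $m^j_a(\bff)=M_j(\bff)$. So \eqref{eq:markov1} and \eqref{eq:markov2} give
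\[
\int\frac1L\sum_j\err_j\,d\nu<\frac1{10}+\frac1{10}+\frac1{20}=\frac14 .
\]

\smallskip
\emph{Step 6: the energy.}
Compose all functions with an affine $1$-Lipschitz map $\ell_2^k\to V$. Work at a point where all the functions of $\F$ are then differentiable, as is the case almost everywhere. Build the tree one question at a time, starting from the constant function $1$ at the root. Asking a question $q$ of level $i$ at a node $a$ replaces the coordinate $\phi_a$ by the pair $\phi_a\cdot(\sqrt q,\sqrt{1-q})$. The second factor is a unit vector, so $\sum|\nabla\phi_a|^2$ increases by exactly
\[
\phi_a^2\,\frac{|\nabla q|^2}{4q(1-q)}\le\frac{\phi_a^2\,q}{2\sigma_i^2}.
\]
Here we used $|\nabla q|\le q/\sigma_i$ and $q\le1/2$. Now $\phi_a^2q$ is the probability of reaching $a$ and receiving the answer yes. Summing over the nodes, we see that $\sigma_j^2\sum_{a\in A_j}|\nabla\phi^j_a|^2$ is at most half the expected weight of the branch. So it is at most $(110L+1)/2\le56L$. This proves \eqref{eq:admissible}.
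\end{proof}

\subsection{Lengths of walks}
Define
\[
\Theta=L^{-1/2}\bigoplus_{j=1}^L\sigma_j\phi^j,\qquad\text{so that}\quad\En(\Theta)\le56L .
\]

\begin{lemma}\label{lem:walk}
Every walk $\omega=(y_0,\dots,y_k)$ satisfies $\|y_k-y_0\|\le2904\len_\Theta(\omega)+8^Ls$.
\end{lemma}

\begin{proof}
Note that $2904=6\cdot484$. By Lemma~\ref{lem:test} it suffices to prove the following: if $f\in\F$ and $\alpha=f(y_k)-f(y_0)\ge s$, then $\len_\Theta(\omega)\ge\alpha/484$.

For $u\in[0,\alpha]$ let $y(u)$ be the first term of the walk at which $f\ge f(y_0)+u$. Then
\[
u\le f(y(u))-f(y_0)<u+\sigma_L .
\]
Fix $j$ and put $h=121\sigma_j\le\alpha/4$. For $0\le u\le\alpha-h$ we have $f(y(u+h))-f(y(u))>120\sigma_j$. So no number $m^j_a(f)$ is within $60\sigma_j$ of both values. Apply \eqref{eq:hellinger} to the set of $a$ with $|f(y(u))-m^j_a(f)|\le60\sigma_j$. This gives
\[
|\phi^j(y(u+h))-\phi^j(y(u))|\ge1-\err_j(y(u),f)-\err_j(y(u+h),f).
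\]
The left side is at most the $\phi^j$-length of the subwalk from $y(u)$ to $y(u+h)$. The step $(y_l,y_{l+1})$ belongs to this subwalk exactly when
\[
u\le\max_{i\le l}f(y_i)-f(y_0)<u+h .
\]
For fixed $l$, the set of such $u$ has measure at most $h$. Integrating over $u$ yields
\[
121\sigma_j\len_{\phi^j}(\omega)\ge\frac{3\alpha}4-2\int_0^\alpha\err_j(y(u),f)\,du .
\]
By the Cauchy--Schwarz inequality, $\len_\Theta(\omega)\ge\frac1L\sum_j\sigma_j\len_{\phi^j}(\omega)$. Averaging over $j$ and using \eqref{eq:error}, we get $121\len_\Theta(\omega)\ge\alpha/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}\label{sec:proofB}
We add one more component, to ensure that points of $Y$ with close images are close. Define $v,\psi:V\to\R^Y$ by
\[
v_a(x)=\exp\Big(-\frac{\|x-a\|}{16r}\Big)\quad(a\in Y),\qquad\psi=v/|v| .
\]
After composition with an affine $1$-Lipschitz map,
\[
\sum_a|\nabla\psi_a|^2\le|v|^{-2}\sum_a|\nabla v_a|^2\le(16r)^{-2}.
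\]
So $\En(8r\psi)\le1/4$. For $y\in Y$ we have $|v(y)|\ge1$, and hence
\[
\sum_{a:\ \|a-y\|>\sigma_L/2}\psi_a(y)^2\le|Y|\,e^{-\sigma_L/(16r)}\le e^{-L^2}\le\tfrac14 .
\]
By \eqref{eq:hellinger}, points $y,y'\in Y$ with $\|y-y'\|>\sigma_L$ satisfy $|\psi(y)-\psi(y')|\ge1/2$. Now put
\[
\Phi=9000\,\Theta\oplus8r\psi .
\]
Then $\En(\Phi)\le9000^2\cdot56L+\frac14\le5\cdot10^9L$, and
\begin{equation}\label{eq:local}
y,y'\in Y,\quad|\Phi(y)-\Phi(y')|\le3r\quad\Longrightarrow\quad\|y-y'\|\le\sigma_L .
\end{equation}

Let $U$ be the open $r$-neighbourhood of $\Phi(Y)$. Let $d_U$ be its path metric, which is infinite between different components. Consider a path of length $\ell$ in $U$ from $\Phi(y)$ to $\Phi(y')$, where $y,y'\in Y$. Cut it into $k=\lfloor\ell/r\rfloor+1$ arcs of length at most $r$. For each division point choose a point of $Y$ whose image is within $r$ of it, choosing $y$ and $y'$ at the two ends. Consecutive images are at distance at most $3r$. By \eqref{eq:local} the chosen points form a walk $\omega$, and
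\[
9000\len_\Theta(\omega)\le3rk\le3(\ell+r).
\]
Since $3\cdot2904<9000$, Lemma~\ref{lem:walk} gives
\begin{equation}\label{eq:dominate}
\|y-y'\|\le d_U(\Phi(y),\Phi(y'))+R_0,\qquad R_0=r+8^Ls\le2^{13}L^216^Lr .
\end{equation}

Write $y^{(i)}$ for the $i$-th coordinate of $y\in\ell_\infty^N$. Define $\Psi:U\to\ell_\infty^N$ by
\[
\Psi(u)^{(i)}=\min_{y\in Y}\big(y^{(i)}+d_U(u,\Phi(y))\big).
\]
Each coordinate is finite and $1$-Lipschitz for $d_U$. On a convex subset of $U$ the metric $d_U$ is Euclidean, so $\Psi$ is $1$-Lipschitz there. In particular it is locally $1$-Lipschitz. By \eqref{eq:dominate}, $y^{(i)}-R_0\le\Psi(\Phi(y))^{(i)}\le y^{(i)}$ for all $y\in Y$ and all $i$. This proves Theorem~\ref{thm:B}.\qed

\section{Proof of Theorem~\ref{thm:A}}

We show by induction on $n$ that $2^{48n}$ is an $n$-constant for every $V=\ell_\infty^N$. By Section~\ref{sec:prelim} this gives $C_n\le2^{48n}$, and then $C_n^*\le e^{(n+1)/2}2^{48n}\le2^{50n}$.

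For $n<100$, Corollary~\ref{cor:elementary} gives the constant $(18\sqrt{en})^{(n+1)/2}\le300^n$, which is enough. So let $n\ge100$, and let $z$ be an $n$-cycle in $V$ with $\Vol(z)<1$. We must show that $\Fill(z)\le2^{48n}$.

\smallskip
\emph{Moving the cycle close to a small set.}
Apply Lemma~\ref{lem:thick} with $\gamma=2^{48(n-1)}$ and $\rho=3n$. We obtain a polyhedral cycle $z'$ within distance $18n$ of a finite set $Y$, with
\begin{equation}\label{eq:first}
\Vol(z')<1,\qquad\Fill(z-z')\le18n,\qquad|Y|\le2^{48n^2}\le e^{36n^2}.
\end{equation}
If $Y$ is empty, then $z'=0$ and we are done. Otherwise apply Theorem~\ref{thm:B} with
\[
L=6n,\qquad r=8^n .
\]
Let $U$ be the open $r$-neighbourhood of $\Phi(Y)$, and put $\beta=2^{18}$. Then $\En(\Phi)\le3\cdot10^{10}n\le\beta^2n$. In particular $\Phi$ is $\beta\sqrt n$-Lipschitz.

Using the John ellipsoid, write each simplex of $z'$ as $\iota(\Delta)$, where $\iota:\ell_2^n\to V$ is affine and $1$-Lipschitz, and the Lebesgue measure of $\Delta$ equals the volume of the simplex. At almost every point of $\Delta$, consider the quadratic forms
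\[
Q_t(v)=(1-t)|v|^2+t\,|d(\Phi\circ\iota)v|^2,\qquad0\le t\le1 .
\]
They have trace at most $\beta^2n$. By the arithmetic--geometric mean inequality,
\begin{equation}\label{eq:det}
\sqrt{\det Q_t}\le\beta^n .
\end{equation}

\smallskip
\emph{Filling in Euclidean space.}
By \eqref{eq:det} with $t=1$, we have $\Vol(\Phi_\#z')<\beta^n$. Corollary~\ref{cor:euclid} gives a filling $b$ of $\Phi_\#z'$ with $\Vol(b)<(6\beta)^{n+1}$. Every point of $\spt b\cup\Phi(\spt z')$ has distance from $\Phi(Y)$ at most
\begin{equation}\label{eq:inU}
\beta\,(n6^{n+4}+18n^{3/2})\le2^{29}n\,6^n<8^n=r ,
\end{equation}
where we used $n\ge100$. So this compact set lies in $U$, and $\Psi$ is Lipschitz on it. Put $F=\Psi\circ\Phi$ on $\spt z'$. The chain $\Psi_\#b$ fills $F_\#z'$. Since $\Psi$ is locally $1$-Lipschitz,
\begin{equation}\label{eq:second}
\Fill(F_\#z')\le(6\beta)^{n+1}\le2^{21(n+1)} .
\end{equation}

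\smallskip
\emph{Joining $z'$ to $F_\#z'$.}
Let $x\in\spt z'$, and choose $y\in Y$ with $\|x-y\|\le18n$. As in \eqref{eq:inU}, $|\Phi(x)-\Phi(y)|<r$. The segment between these two points lies in $U$, so $\|F(x)-\Psi(\Phi(y))\|\le r$. Therefore
\[
\|F(x)-x\|\le r+2^{13}(6n)^2\,2^{24n}\,r+18n\le2^{19}n^2\,2^{27n}\le2^{28n}.
\]
On each simplex consider the homotopy $\Gamma(t,\xi)=(1-t)\iota(\xi)+tF(\iota(\xi))$. Almost everywhere,
\[
\|d\Gamma(\tau,v)\|\le2^{28n}|\tau|+(1-t)|v|+t\,|d(\Phi\circ\iota)v|\le2^{28n}|\tau|+\sqrt{Q_t(v)} .
\]
By \eqref{eq:homotopy} and \eqref{eq:det},
\begin{equation}\label{eq:third}
\Fill(z'-F_\#z')\le\sqrt{e(n+1)}\;2^{28n}\beta^n\Vol(z')\le\sqrt{e(n+1)}\;2^{46n}.
\end{equation}

Adding \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:third}, we conclude that
\[
\Fill(z)\le18n+2^{21(n+1)}+\sqrt{e(n+1)}\;2^{46n}\le2^{48n}.
\]
This completes the induction and the proof of Theorem~\ref{thm:A}.\qed

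\end{document}
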